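\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, geometry, enumitem, hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Fell}{\mathbb{F}_\ell}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\HN}{\mathrm{HN}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dimtrg}{dim.trg}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}[subsubsection]{Theorem}
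\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generic sections in $p$-adic geometry]{On generic sections and Harder-Narasimhan filtrations in $p$-adic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Zariski dense section of a smooth scheme over the Fargues-Fontaine curve is very free. We deduce a dimension formula for the moduli space of sections of an arbitrary quasi-projective scheme, and show that the Harder-Narasimhan filtration of a vector bundle along a general very free section extends to an \'etale neighborhood of the section. The latter result decides which linear systems of extensions contain a semistable bundle, and gives an exact restriction theorem for maps from the curve to flag varieties.
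\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main results}$ $

The curve of Fargues and Fontaine \cite{FF} turns many questions of $p$-adic Hodge theory into questions about families of vector bundles. The first thing to ask about such a family is whether its general member is semistable. For the family of all extensions of one bundle by another, the answer is due to Birkbeck et al.\ \cite{BFH} when the two bundles are semistable, and to Hong \cite{Hon1} in general. Hong \cite{Hon2} and Chen-Tong \cite{CT} later classified all extensions inductively. For Schubert varieties in the $B_{\mathrm{dR}}^+$-Grassmannian, Gleason-Louren\c{c}o \cite{GL} proved that the admissible locus is dense and connected.

These results rest on dimension counts for auxiliary moduli spaces of sections over the curve, and the counts exploit the symmetries of the particular family. The main general tool for such spaces is the Jacobian criterion of Fargues-Scholze \cite{FS}, which applies only where the tangent bundle has positive slopes. Ivanov-Weinstein \cite{IW} and Howe \cite{How} study where this condition fails for moduli of local shtukas. Elsewhere little is known; as Hong points out in \cite[\S3.1]{Hon1}, even the dimension of a space of surjections with a prescribed kernel is hard to control.

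In this article, we treat arbitrary algebraic families. We show that the Jacobian criterion reaches every point of every moduli space of sections once we pass to algebraic subvarieties, and that the instability of a general member of a family always has an algebraic cause.

Let us set up some notation. Fix an algebraically closed perfectoid field $F$ of characteristic $p$, and let $X$ be the associated schematic Fargues-Fontaine curve over $\Q_p$. Each algebraically closed perfectoid extension $F'$ of $F$ has its own curve $X'$, which maps to $X$. By a \emph{section} of a quasi-projective $X$-scheme $Z$ we mean an $X$-morphism $s: X' \to Z$ for some $F'$. Sections are the geometric points of a diamond $\Mcal_Z$ over $F$. A section $s$ of a smooth $X$-scheme $Y$ is \emph{very free} if all slopes of $T_s := s^*T_{Y/X}$ are positive. The Jacobian criterion says that very free sections form an open subdiamond $\Mcal_Y^\sm$ which is cohomologically smooth.

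\begin{thm}\label{main}
Let $Y$ be a smooth quasi-projective $X$-scheme. Every section $s: X' \to Y$ with Zariski dense image is very free.
\end{thm}

The analogue for an algebraic curve over a field $k$ is false, as shown by a constant map to $\mathbb{A}^1$ whose value is transcendental over $k$.

Every section of every $Z$ lifts to a smooth birational model of its Zariski closure. By Theorem \ref{main}, the diamond $\Mcal_Z$ is therefore covered by the smooth diamonds $\Mcal_Y^\sm$ attached to these models. This determines its Krull dimension.

\begin{thm}\label{dimension}
Let $Z$ be a quasi-projective $X$-scheme, and let $\Mcal$ be a nonempty partially proper open subdiamond of $\Mcal_Z$. Then we have
\[ \dim \Mcal = \dimtrg \Mcal = \sup_{(Y, t)} \deg(T_t), \]
where $Y$ runs over the smooth integral quasi-projective $X$-schemes with a birational morphism to an integral closed subscheme of $Z$, and $t$ runs over the very free sections of $Y$ which map into $\Mcal$.
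\end{thm}

The theorem also applies to every Harder-Narasimhan (HN) stratum of $\Mcal_Z$, and thus to the spaces of surjections mentioned above. The formula is geometric; we do not claim a closed expression in terms of polygons.

Our next result describes the general member of a family of vector bundles.

\begin{thm}\label{generic HN}
Let $\Vcal$ be a vector bundle on a smooth connected quasi-projective $X$-scheme $Y$, and let $\Mcal$ be a connected component of $\Mcal_Y^\sm$. There is a dense connected open subdiamond $\Mcal^\circ \subset \Mcal$, whose complement has smaller dimension, with the following properties:
\begin{enumerate}[label=(\roman*)]
\item The polygon $\HN(s^*\Vcal)$ is the same for all sections $s$ in $\Mcal^\circ$.
\item Each $s$ in $\Mcal^\circ$ lifts to an \'etale $Y$-scheme on which $\Vcal$ has a filtration by subbundles that pulls back to the HN filtration of $s^*\Vcal$.
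\item The HN filtrations of all $s$ in $\Mcal^\circ$, regarded as sections of a flag bundle of $\Vcal$, together have a Zariski closure which is integral and generically finite over $Y$.
\end{enumerate}
\end{thm}

In particular, the general bundle $s^*\Vcal$ is semistable unless $\Vcal$ has a destabilizing subbundle on an \'etale neighborhood of $s$. We give two applications in which the polygon becomes explicit.

For the first one, fix a map $\Ncal \otimes \Fcal \to \Dcal$ of vector bundles on $X$. Each $\xi \in H^1(X, \Ncal)$ gives an extension
\[ 0 \longrightarrow \Dcal \longrightarrow \Ecal_\xi \longrightarrow \Fcal \longrightarrow 0. \]
Call a pair of subbundles $\Dcal' \subset \Dcal$ and $\Fcal' \subset \Fcal$ \emph{closed} if $\Ncal \otimes \Fcal'$ maps into $\Dcal'$.

\begin{cor}\label{extensions}
There is a lowest polygon among the $\HN(\Ecal_\xi)$. It is the upper convex hull of the points $\big(\rk(\Dcal' \oplus \Fcal'), \deg(\Dcal' \oplus \Fcal')\big)$ for all closed pairs. In particular, some $\Ecal_\xi$ is semistable if and only if every nonzero closed pair satisfies $\mu(\Dcal' \oplus \Fcal') \leq \mu(\Dcal \oplus \Fcal)$.
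\end{cor}

The last condition has the form of King's stability condition for quiver representations \cite{Kin}. For $\Ncal = \Fcal^\vee \otimes \Dcal$, the closed pairs are those with $\Fcal' = 0$ or $\Dcal' = \Dcal$, and we recover the main theorem of \cite{Hon1}. Other choices of $\Ncal$ treat extensions with extra structure, which the classification in \cite{Hon2, CT} does not see. For instance, take $\Dcal = \Ocal(-1) \oplus \Ocal(-2)$ and $\Fcal = \Dcal^\vee$. A semistable extension exists, but none comes from $\Ncal = \wedge^2 \Dcal$, since $(\Ocal(-1), \Ocal(2))$ is then a closed pair.

The second application is an exact form of the restriction theorem of Mehta-Ramanathan. Let $Y_0$ be a flag variety of a split reductive group over $\Q_p$. A map from the curve to $Y_0$ has a degree $\alpha: \Pic(Y_0) \to \Z$. For a vector bundle $\Vcal$ on $Y_0$, let $\HN_\alpha(\Vcal)$ be its usual HN polygon with respect to $\alpha$, that is, the upper convex hull of the points $(\rk \Acal, \alpha(\det \Acal))$ for coherent subsheaves $\Acal \subset \Vcal$.

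\begin{cor}\label{restriction}
For $s$ in a dense open subset of the space of very free sections of $Y_0 \times X$ of degree $\alpha$, we have $\HN(s^*\Vcal) = \HN_\alpha(\Vcal)$. In particular, for every $e \geq 1$, a slope semistable vector bundle on $\PP^n_{\Q_p}$ has semistable pullback along some map $X \to \PP^n$ of degree $e$.
\end{cor}

No lower bound on the degree is needed. In contrast, the tangent bundle of $\PP^n$ with $n \geq 2$ is unstable on every line.

\subsection{Outline of the proof}$ $

The only analytic input for Theorem \ref{main} is a rigidity statement: a section whose tangent bundle has no positive slope is already defined over $F$. To reduce to this case, we repeatedly lift $s$ to a Grassmann bundle by means of the positive part of its tangent bundle. The positive parts stabilize and define a foliation. We show that its leaves are algebraic by the counting argument of Hartshorne \cite{Har}, Bost \cite{Bos} and Bogomolov-McQuillan \cite{BM}, using degrees in place of dimensions of spaces of sections. The use of slopes to prove integrability is also familiar from that theory. We then enlarge the field of first integrals slightly, so that it has a model whose tangent bundle has no positive slope. Rigidity forces this field to be trivial, which means that the foliation is the whole tangent bundle.

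Theorem \ref{main} lets us bound the number of parameters on which a section depends in terms of degrees of tangent bundles. Comparing this bound with the Jacobian criterion, we obtain a generic smoothness theorem for spaces of sections (Theorem \ref{generic smoothness}) and the dimension formula. Theorem \ref{generic HN} follows from generic smoothness for the flag bundle of $\Vcal$, together with a connectedness argument of Hansen \cite{Han}.

\section{Preliminaries}

\subsection{The Fargues-Fontaine curve}$ $

By an \emph{extension} of $F$ we always mean a complete algebraically closed valued field containing $F$. We write $X, X', X''$ for the curves attached to $F, F', F''$, and $K, K'$ for the function fields of $X, X'$. A vector bundle is \emph{positive} (resp.\ \emph{nonnegative}, \emph{negative}) if all its slopes are so; the zero bundle has all three properties. We write $\Vcal^{>0}$ for the largest positive subbundle of $\Vcal$.

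\begin{prop}[\cite{FF}]\label{curve}
The curve $X$ has the following properties:
\begin{enumerate}[label=(\arabic*)]
\item It is an integral regular noetherian $\Q_p$-scheme of dimension $1$, and $\Pic(X) \cong \Z$ is generated by the ample bundle $\Ocal(1)$.
\item Each nonzero global section of $\Ocal(1)$ has a single simple zero, and all closed points arise in this way. The residue field of a closed point is an algebraically closed untilt of $F$.
\item Every vector bundle is a direct sum of stable bundles $\Ocal(\lambda)$ with $\lambda \in \Q$, and slopes add under tensor products. The bundle $\Ocal(\lambda)$ is globally generated for $\lambda \geq 0$ and has no nonzero global section for $\lambda<0$.
\item For every extension $F'$, the map $X' \to X$ pulls $\Ocal(\lambda)$ back to $\Ocal(\lambda)$.
\end{enumerate}
\end{prop}

It follows that each closed point of $X$ has a unique preimage in $X'$, where a uniformizer remains a uniformizer. The other points of $X'$ map to the generic point of $X$. We also note that a vector bundle is nonnegative as soon as its global sections span its generic fiber.

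\begin{lemma}\label{degree lemma}
Let $\Pcal$ be a positive vector bundle. Every proper subsheaf of $\Pcal$ has smaller degree. If a map of vector bundles $\Pcal' \to \Pcal$ is injective on global sections, then $\deg(\Pcal') \leq \deg(\Pcal)$, with equality only for an isomorphism.
\end{lemma}

\begin{proof}
Every nonzero coherent quotient of $\Pcal$ has positive degree, which gives the first statement. The second one follows because the kernel of $\Pcal' \to \Pcal$ is negative.
\end{proof}

\begin{lemma}\label{counting}
Let $\Pcal$ be a positive vector bundle of rank $r$ with least slope $\lambda$, and let $a, c \geq 0$ be integers. Let $\Rcal$ be a vector bundle with slopes at least $-c$. Suppose that $\Rcal$ has a finite filtration $\Rcal = \Rcal^0 \supset \Rcal^1 \supset \cdots \supset 0$ such that $\Rcal^k/\Rcal^{k+1}$ embeds into $\mathrm{Sym}^k(\Pcal^\vee) \otimes \Ocal(a)$. Then we have
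\[ \rk(\Rcal) \leq 2 \binom{\lfloor 2(a+c)/\lambda \rfloor + r}{r}. \]
\end{lemma}

\begin{proof}
Let $\rho_k$ be the rank of $\Rcal^k/\Rcal^{k+1}$. We have $-c \rk(\Rcal) \leq \deg(\Rcal) \leq \sum \rho_k(a - k\lambda)$, and so $\sum k\rho_k \leq \rk(\Rcal)(a+c)/\lambda$. Hence the indices $k \leq 2(a+c)/\lambda$ account for at least half of $\rk(\Rcal)$. We conclude by $\rho_k \leq \rk \mathrm{Sym}^k(\Pcal^\vee)$.
\end{proof}

\subsection{Diamonds of sections}$ $

We fix a prime $\ell \neq p$. The dimension of a diamond is the Krull dimension of its topological space.

\begin{defn}
For a quasi-projective $X$-scheme $Z$, let $\Mcal_Z$ be the sheaf which sends an affinoid perfectoid space $S$ over $F$ to the set of $X$-morphisms $X_S \to Z$.
\end{defn}

An immersion $Z \to \PP^N_X$ induces a locally closed immersion $\Mcal_Z \to \Mcal_{\PP^N_X}$, and $\Mcal_Z$ is a locally spatial diamond \cite[\S IV.4]{FS}. It is partially proper, as the schematic curve $X_S$ for $S = \mathrm{Spa}(R, R^+)$ does not depend on $R^+$.

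\begin{thm}[{\cite[Theorem IV.4.2]{FS}}]\label{jacobian}
For a smooth quasi-projective $X$-scheme $Y$, the very free sections form an open subdiamond $\Mcal_Y^\sm \subset \Mcal_Y$. It is $\ell$-cohomologically smooth over $F$, of $\ell$-dimension $\deg(T_s)$ at $s$. The same holds over an affinoid perfectoid base $S$ for smooth quasi-projective $X_S$-schemes.
\end{thm}

\begin{cor}\label{etale open}
If $Y' \to Y$ is an \'etale morphism of quasi-projective $X$-schemes, then $\Mcal_{Y'} \to \Mcal_Y$ is open.
\end{cor}

\begin{proof}
For $S \to \Mcal_Y$, apply Theorem \ref{jacobian} to $Y' \times_Y X_S$, whose tangent bundle is zero. Cohomologically smooth maps are open by \cite[Proposition 23.11]{Sch}.
\end{proof}

We also use that HN polygons are upper semicontinuous in families, and that HN filtrations exist in families with constant polygon (\cite[\S7.4]{KL}, \cite[Theorem II.2.19]{FS}).

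\begin{defn}
The \emph{transcendence degree} $\td(s)$ of a section $s \in Z(X')$ is the least $n$ such that, after enlarging $F'$, the section $s$ is defined over the completed algebraic closure of $F(c_1, \dots, c_n)$ for some $c_i \in F'$.
\end{defn}

This number depends only on the point of $|\Mcal_Z|$ given by $s$. The same definition applies to points of any diamond over $F$, and the supremum over all points is the invariant $\dimtrg$ of \cite[\S21]{Sch}.

\begin{prop}[{\cite[Lemma 21.6, Propositions 21.11 and 21.16]{Sch}}]\label{cd}
A spatial diamond $S$ over $F$ satisfies $\dim S \leq \dimtrg S$. The cohomology of an \'etale $\Fell$-sheaf on $S$ vanishes in degrees greater than $\dim S + \dimtrg S$.
\end{prop}

The second part of the next lemma follows Hansen \cite[Corollary 4.11]{Han}.

\begin{lemma}\label{smooth diamonds}
Let $\Mcal$ be a nonempty partially proper locally spatial diamond over $F$ which is $\ell$-cohomologically smooth of pure dimension $d$. Assume that $\dimtrg \Mcal \leq d$.
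\begin{enumerate}[label=(\arabic*)]
\item $\Mcal$ is locally connected of dimension $d$, and its points of transcendence degree $d$ are dense.
\item If $\Mcal$ is connected and $N \subset \Mcal$ is a closed generalizing subset with $\dimtrg N < d$, then $\Mcal \setminus N$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the dualizing complex as $\LL[2d]$, with $\LL$ a local system of rank one. For every open $U \subset \Mcal$, the space $H^0(U, \Fell)$ is the dual of $H^{2d}_c(U, \LL)$.

Let $U$ be nonempty and quasicompact. Then $H^{2d}_c(U, \LL)$ is nonzero, and is finite by \cite[Proposition 23.12]{Sch}. In particular, $U$ has finitely many connected components. The closure $\overline{U}$ is the canonical compactification of $U$; it is spatial and has the same rank one points as $U$. Since $H_c^*(U, \LL)$ is the cohomology of a sheaf on $\overline{U}$, Proposition \ref{cd} gives
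\[ 2d \leq \dim \overline{U} + \dimtrg \overline{U} \leq 2 \dimtrg U \leq 2d. \]
This proves (1). The same vanishing bound for the quasicompact open subsets of $N$ shows that $H^i_c(N, \LL) = 0$ for $i > 2d-2$. Hence $H_c^{2d}(\Mcal \setminus N, \LL) \cong H_c^{2d}(\Mcal, \LL)$, and (2) follows by duality.
\end{proof}

\section{Zariski dense sections}

Throughout this section, we fix an extension $F'$ of $F$.

\subsection{Rigid sections}$ $

For $e \geq 0$, the space $H^0(X, \Ocal(e))$ is a $\Q_p$-Banach space under the multiplicative Gauss norm, which is induced by $\|\sum [a_n]p^n\| = \sup |a_n|p^{-n}$ \cite{FF}. The norm is unchanged by extensions of $F$. A map of nonnegative vector bundles induces a map with closed image on global sections. Indeed, it defines a morphism of Banach-Colmez spaces \cite{LB}, and these form an abelian category on which taking points is an exact functor to Banach spaces \cite{Col}.

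\begin{prop}\label{rigidity}
Let $Y$ be a smooth quasi-projective $X$-scheme. Every section $s \in Y(X')$ with $T_s^{>0} = 0$ is defined over $F$.
\end{prop}

\begin{proof}
Choose an immersion $Y \to \PP^N_X$, and represent $s$ by a nowhere vanishing vector $f \in H^0(X', \Ocal(e))^{N+1}$. The closure of $Y$ is cut out by a finite tuple $g$ of homogeneous forms with coefficients in $H^0(X, \Ocal(c))$ for some $c \geq 0$.

Let $\mathfrak{B}$ be the Berkovich spectrum of the perfectoid algebra $F' \widehat{\otimes}_F F'$. As $F$ is algebraically closed, the tensor norm is multiplicative \cite[\S3]{Poi}. Thus the algebra has no nontrivial idempotents, and $\mathfrak{B}$ is connected \cite[\S7.4]{Ber}. Choose an extension $F''$ of $F'$ together with an embedding of the residue field of each $b \in \mathfrak{B}$ into $F''$, compatibly with the first factor $F'$. The second factor then carries $f$ to a vector $f_b$ in the Banach space $H := H^0(X'', \Ocal(e))^{N+1}$. We have $g(f_b) = 0$, since $g$ is defined over $F$.

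Put $\delta(b) := \|f_b - f\|$. The difference of the two pullbacks of $f$ is a uniform limit of finite sums $\sum [a_n]p^n$ with $a_n \in F' \widehat{\otimes}_F F'$. Hence $\delta$ is continuous on $\mathfrak{B}$. It vanishes at the diagonal point, so its image is an interval containing $0$.

Let $D$ be the derivative at $f$ of the polynomial map $g$ on $H$. It comes from a map of vector bundles whose kernel is the tangent bundle of the affine cone along $f$, which is an extension of $T_s$ by $\Ocal$. This kernel has no positive slope, so $\ker(D)$ has finite dimension over $\Q_p$. Since $D$ has closed image, the open mapping theorem gives constants $c_1, c_2$ such that every $h \in H$ with $\|h\| \leq 1$ and $g(f+h) = 0$ satisfies
\[ \mathrm{dist}(h, \ker(D)) \leq c_1 \|Dh\| \leq c_2 \|h\|^2. \]
If such an $h$ is small, the ultrametric inequality shows that $\|h\|$ is the norm of an element of $\ker(D)$. A norm on a finite dimensional $\Q_p$-vector space takes countably many values. Therefore $\delta$ takes only countably many small values, and must vanish identically.

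The two pullbacks of $f$ are thus equal. By v-descent \cite[Proposition II.2.1]{FS}, the vector $f$ is defined over $F$, and so is $s$.
\end{proof}

\subsection{Models of function fields}$ $

For a section $s \in Z(X')$, let $K(s) \subset K'$ be the residue field of $Z$ at the image of the generic point of $X'$.

\begin{defn}
Let $L \subset K'$ be a finitely generated field extension of $K$. A \emph{model} of $L$ is a smooth integral quasi-projective $X$-scheme $Y$ with function field $L$, together with a section $s_Y \in Y(X')$ which induces the inclusion $L \subset K'$. We put $T_Y := s_Y^*T_{Y/X}$ and $\Omega_Y := s_Y^*\Omega_{Y/X}$.
\end{defn}

Since $K$ has characteristic zero, we may regard $\Omega_Y$ as a subsheaf of the constant sheaf $\Omega_{K'/K}$ on $X'$, with generic fiber $\Omega_{L/K} \otimes_L K'$. If $s_Y$ factors through another model $Y'$, then $\Omega_Y \subset \Omega_{Y'}$. Proposition \ref{rigidity} has the following consequence:
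\begin{equation}\label{rigid model}
\text{if $L$ has a model $Y$ with $\Omega_Y$ nonnegative, then $L = K$.}
\end{equation}

\begin{lemma}\label{models}
Let $L \subset K'$ be finitely generated over $K$. Given finitely many quasi-projective $X$-schemes $Z_i$ and sections $s_i \in Z_i(X')$ with $K(s_i) \subset L$, there is a model of $L$ through which all $s_i$ factor.
\end{lemma}

\begin{proof}
Choose an integral projective $X$-scheme $\overline{Y}$ with function field $L$ which maps to a projective closure of each $Z_i$. As a Dedekind scheme of characteristic zero, $X$ is excellent. By resolution of singularities \cite{Tem}, we may therefore take $\overline{Y}$ to be regular. The inclusion $L \subset K'$ extends to a map $X' \to \overline{Y}$ by properness.

We claim that $\overline{Y} \to X$ is smooth along the image of $X'$. The generic fiber is regular, hence smooth. Let $x' \in X'$ lie over a closed point $x \in X$, and let $y$ be its image in $\overline{Y}$. A uniformizer at $x$ is a uniformizer at $x'$, so it does not lie in $\mathfrak{m}_y^2$. The fiber over $x$ is thus regular, hence smooth, at $y$. We obtain the desired model by intersecting the smooth locus with the preimages of the $Z_i$.
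\end{proof}

In particular, we can arrange for finitely many given elements $f \in L$ to extend to morphisms $Y \to \PP^1$. Then $df$ is a section of $\Omega_Y$ wherever $f$ is regular on $X'$, and $\dlog f$ is a section of $\Omega_Y$ wherever $f$ is a unit.

\begin{lemma}\label{saturation}
Let $x$ be a closed point of $X'$, and let $L \subset K'$ be finitely generated over $K$. Assume that the valuation at $x$ is trivial on $L$, or that $L$ contains a uniformizer at $x$. Let $Y$ be a model of any field. Then each element of $\Omega_{Y, x} \cap (\Omega_{L/K} \otimes_L K')$ lies in $\Omega_{B, x}$ for some model $B$ of $L$.
\end{lemma}

\begin{proof}
Put $O := \Ocal_{X', x}$ and $R := L \cap O$. By our assumption, $R \to O$ is a regular homomorphism of noetherian rings. Hence $O$ is a filtered colimit of smooth $R$-algebras by Popescu's theorem \cite{Pop}, and $\Omega_{O/R}$ is torsion free. The given element comes from $\Omega_{X'/X, x}$ and vanishes in $\Omega_{K'/L}$, so it vanishes in $\Omega_{O/R}$. It is therefore a finite sum $\sum a_i\, df_i$ with $a_i \in O$ and $f_i \in R$. Take a model $B$ on which the $f_i$ extend to morphisms to $\PP^1$.
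\end{proof}

\subsection{Main theorem}$ $

We divide the proof of Theorem \ref{main} into two propositions. For a model $Y$, we write $\Omega_Y^{\geq 0}$ for the largest nonnegative subbundle of $\Omega_Y$. It is the annihilator of $T_Y^{>0}$.

\begin{prop}\label{first integrals}
Let $Y$ be a model. There exist a model $Y'$ through which $s_Y$ factors, and a subfield $C \subset K'$ finitely generated over $K$, such that the generic fiber of $\Omega_{Y'}^{\geq 0}$ is $\Omega_{C/K} \otimes_C K'$.
\end{prop}

\begin{proof}
\emph{Step 1: a tower of models.} Put $Y_0 := Y$. Given a model $Y_k$ with function field $L_k$, put $\Pcal_k := T_{Y_k}^{>0}$. This subbundle defines a lift of $s_{Y_k}$ to a Grassmann bundle $\mathrm{Gr}_k$ of $T_{Y_k/X}$. Let $L_{k+1} \subset K'$ be the residue field of the lift, and let $Y_{k+1}$ be a model of $L_{k+1}$ through which the lift factors.

The bundle $T_{Y_{k+1}}$ is a subsheaf of the pullback of $T_{\mathrm{Gr}_k/X}$. Hence the kernel of $T_{Y_{k+1}} \to T_{Y_k}$ embeds into the negative bundle $\Pcal_k^\vee \otimes (T_{Y_k}/\Pcal_k)$. It follows that $\Pcal_{k+1} \to \Pcal_k$ is injective on global sections. By Lemma \ref{degree lemma}, this map is an isomorphism for all large $k$. We discard finitely many terms and identify all $\Pcal_k$ with one bundle $\Pcal$ of rank $r$. If $r = 0$, we take $Y' = Y_0$ and $C = L_0$. From now on we assume $r > 0$.

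\smallskip
\emph{Step 2: commuting derivations.} Put $L_\infty := \bigcup L_k$. Each vector in the generic fiber $\Pcal_{K'}$ defines a $K$-derivation $L_\infty \to K'$. Choose $u_1, \dots, u_r \in L_0$ whose differentials restrict to a basis of $\Pcal_{K'}^\vee$, and let $\partial_1, \dots, \partial_r$ be the dual basis. In the chart of $\mathrm{Gr}_k$ given by the $du_i$, we see that $L_{k+1}$ is generated by $L_k$ and the sets $\partial_i(L_k)$. So $L_\infty$ is the smallest field that contains $L_0$ and is stable under the $\partial_i$.

We also need an integral version of this statement. Let $x$ be a closed point of $X'$, and let $O_k \subset \Ocal_{X', x}$ be the local ring of $Y_k$ at the image of $x$. We can choose the $u_i$ in $O_0$ so that the $du_i$ give a basis of $\Pcal_x^\vee$; we then call them \emph{adapted} to $x$. In this case, the $du_i$ trivialize the tautological subbundle on $Y_{k+1}$ near the image of $x$. The dual basis induces the $\partial_i$, and therefore
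\begin{equation}\label{integrality}
\partial_i(O_k) \subset O_{k+1}.
\end{equation}

We claim that the $\partial_i$ commute. On $Y_{k+1}$, let $\mathcal{I}$ be the annihilator of the tautological subbundle in the pullback of $\Omega_{Y_k/X}$. A local section $\omega$ of $\mathcal{I}$ gives a $1$-form on $Y_{k+1}$ whose pullback to $X'$ kills $\Pcal$. Hence the restriction of $d\omega$ to $\wedge^2\Pcal$ is $\Ocal_{Y_{k+1}}$-linear in $\omega$. We obtain a map of vector bundles
\[ \Omega_{Y_k}^{\geq 0} = s_{Y_{k+1}}^*\mathcal{I} \longrightarrow \wedge^2 \Pcal^\vee, \]
which is zero because its source is nonnegative and its target is negative. For $\omega$ in the generic fiber of $\mathcal{I}$, Cartan's formula now gives $\omega([\partial_i, \partial_j]) = -d\omega(\partial_i, \partial_j) = 0$. Thus the restriction of $[\partial_i, \partial_j]$ to $L_k$ lies in $\Pcal_{K'}$. It kills $u_1, \dots, u_r$, so it is zero, as claimed.

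We therefore have a $K$-algebra homomorphism
\[ \tau: L_\infty \longrightarrow K'[\![a_1, \dots, a_r]\!], \qquad \tau(f) = \sum_I \frac{\partial^I f}{I!}\, a^I. \]
By the chain rule, another choice $u'$ of the $u_i$ changes $\tau$ by the formal change of variables $a_i' = \tau(u_i') - u_i'$. Its linear part is the change of basis from $du$ to $du'$ in $\Pcal_{K'}^\vee$.

\smallskip
\emph{Step 3: algebraicity.} Choose an immersion $Y_0 \to \PP^N_X$, and let $\Ocal(e)$ be the pullback of the hyperplane bundle to $X'$; we have $e \geq 0$. Let $y_0, \dots, y_N \in L_0$ be homogeneous coordinates of the generic point of $Y_0$. Consider the trivial bundle on $X'$ of forms $g$ of degree $m$ in $N+1$ variables. We filter it by subbundles according to the order of vanishing of the power series $g(\tau(y_0), \dots, \tau(y_N))$. Let $\Rcal_m$ be its quotient by the forms for which this series is zero. Then $\Rcal_m$ is nonnegative and carries a finite filtration.

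Taking the leading term of the series embeds the generic fiber of the $k$-th graded piece into that of $\mathrm{Sym}^k(\Pcal^\vee) \otimes \Ocal(me)$. Neither the filtration nor this embedding depends on the choice of the $u_i$ or on the scaling of the $y_i$. At a closed point $x$, choose the $u_i$ adapted to $x$, and scale the $y_i$ so that they lie in $O_0$ and one of them is a unit. By \eqref{integrality}, the series $\tau(y_i)$ then have coefficients in $\Ocal_{X', x}$. So the embedding is regular at every $x$, and Lemma \ref{counting} yields $\rk(\Rcal_m) = O(m^r)$.

The rank of $\Rcal_m$ is the dimension of the $K'$-span of the monomials of degree $m$ in the $\tau(y_i)$. Hence $\tau(L_0)$ generates a field of transcendence degree at most $r$ over $K'$.

\smallskip
\emph{Step 4: the field of constants.} Let $C \subset L_\infty$ be the common kernel of the $\partial_i$. The $u_i$ are algebraically independent over $C$, since $\partial_i u_j = \delta_{ij}$. Let $f \in L_0$. By Step 3, there are distinct monomials $g_j$ in $f, u_1, \dots, u_r$ and elements $c_j \in K'$, not all zero, with
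\[ \sum_j c_j\, \partial^I g_j = 0 \quad \text{ for all } I. \]
Take such a relation with the fewest terms and with $c_1 = 1$. The $c_j$ are then the unique solution of a linear system over $L_\infty$, so they lie in $L_\infty$. Differentiating gives the shorter relation $\sum_j (\partial_i c_j)\, \partial^I g_j = 0$, and thus $c_j \in C$. This shows that $f$ is algebraic over $C(u_1, \dots, u_r)$.

Consequently, there is a subfield $C_0 \subset C$, finitely generated over $K$, such that $L_0C_0$ is algebraic over $C_0(u_1, \dots, u_r)$. The latter field is stable under the $\partial_i$, hence so is $L_0C_0$. By Step 2, we find $L_\infty = L_0C_0$. In particular, $L_\infty$ is finitely generated over $K$ and equals $L_k$ for some $k$. Its subfield $C$ is finitely generated as well, and $L_k$ has transcendence degree $r$ over $C$.

The subspace $\Omega_{C/K} \otimes_C K'$ of $\Omega_{L_k/K} \otimes_{L_k} K'$ has codimension $r$ and kills $\Pcal_{K'}$. It is therefore the generic fiber of $\Omega_{Y_k}^{\geq 0}$, and we take $Y' = Y_k$.
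\end{proof}

\begin{prop}\label{no first integrals}
Let $Y$ be a model, and let $C \subset K'$ be finitely generated over $K$. If the generic fiber of $\Omega_Y^{\geq 0}$ is $\Omega_{C/K} \otimes_C K'$, then $C = K$.
\end{prop}

\begin{proof}
Write $\Acal := \Omega_Y^{\geq 0}$, and choose a model $B_0$ of $C$. The sheaves $\Acal$ and $\Omega_{B_0}$ have the same generic fiber, so they agree away from a finite set $\Sigma$ of closed points of $X'$. Let $\Sigma' \subset \Sigma$ consist of the points whose valuation is nontrivial on $C$.

Choose linearly independent elements $z, z' \in H^0(X, \Ocal(1))$ such that $z$ does not vanish on $\Sigma$. For each $x \in \Sigma'$, choose a nonzero $z_x \in H^0(X', \Ocal(1))$ which vanishes at $x$, and put $w_x := z_x/z$. This is a uniformizer at $x$. Choose also $c_x \in C^\times$ with valuation $n_x \neq 0$ at $x$, and put $v_x := c_x w_x^{-n_x}$. Let $C'$ be the field generated over $C$ by the $w_x$.

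We apply Lemma \ref{saturation} to generators of the stalk $\Acal_x$, using the field $C'$ for $x \in \Sigma'$ and the field $C$ for $x \in \Sigma \setminus \Sigma'$. By Lemma \ref{models}, there is a model $B$ of $C'$ which maps to $B_0$ and to the finitely many models so obtained. Then $\Acal \subset \Omega_B$. We also arrange that $w_x$, $w_xz/z'$ and $v_x$ extend to morphisms $B \to \PP^1$ for each $x \in \Sigma'$.

Let $\widetilde{\Acal}$ be the saturation of $\Acal$ in $\Omega_B$, which is again nonnegative. The classes of the forms $\dlog w_x$ span the generic fiber of $\Omega_B/\widetilde{\Acal}$. We check that each of them is a global section.
\begin{itemize}
\item Away from $x$ and the zero of $z$, the function $w_x$ is a unit.
\item At the zero of $z$, the function $w_xz/z'$ is a unit. It has the same logarithmic differential as $w_x$, because $z/z' \in K$.
\item At $x$, we have $n_x \dlog w_x = \dlog c_x - \dlog v_x$. Here $\dlog c_x$ lies in the generic fiber of $\Acal$, and $v_x$ is a unit.
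\end{itemize}
Hence $\Omega_B/\widetilde{\Acal}$ is nonnegative, and so is $\Omega_B$. By \eqref{rigid model}, we conclude that $C' = K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $s$ has dense image, $Y$ is a model of $K(s)$. Take $Y'$ and $C$ as in Proposition \ref{first integrals}. Proposition \ref{no first integrals} gives $C = K$, which means that $\Omega_{Y'}$ is negative. Its subsheaf $\Omega_Y$ is then negative, so $T_s$ is positive.
\end{proof}

\section{Generic sections}

\subsection{Generic smoothness and the dimension formula}$ $

\begin{prop}\label{td bound}
Let $\pi: Y_1 \to Y$ be a morphism of smooth quasi-projective $X$-schemes. Let $t \in Y_1(X')$ be a section, and put $s := \pi \circ t$ and $\Ncal := \ker(T_t \to T_s)$. Then we have
\[ \td(s) \leq \deg(T_t^{>0}) - \deg(\Ncal^{>0}). \]
In particular, $\td(s) \leq \deg(T_s^{>0})$ for every section $s$ of $Y$.
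\end{prop}

\begin{proof}
The right side is nonnegative by Lemma \ref{degree lemma}. We argue by induction on its value, allowing the base field $F$ to vary.

Suppose first that $T_t^{>0} \subset \Ncal$. Let $Y_2$ be a model of $K(t)$ through which $t$ factors. By Theorem \ref{main}, the bundle $T_{Y_2}$ is positive. It thus maps into $T_t^{>0}$, and to zero in $T_s$. So every $K$-derivation of $K(t)$ kills $K(s)$, and $K(s)$ is algebraic over $K$. Now \eqref{rigid model} gives $K(s) = K$, and therefore $\td(s) = 0$.

Otherwise, choose a closed point $x \in X$, with preimage $x' \in X'$, such that $T_t^{>0} \to T_s$ is nonzero on the fiber at $x'$. Choose a function $g$ on $Y$ near $s(x')$ whose differential is nonzero on the image of this fiber. The value $c := g(s(x'))$ lies in an algebraically closed untilt of $F'$, so $c = c_1^\sharp$ for some $c_1 \in F'$. Let $F_1 \subset F'$ be the completed algebraic closure of $F(c_1)$, with curve $X_1$. Then $c$ lies in the residue field of the point $x_1 \in X_1$ over $x$.

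We base change $Y$ and $Y_1$ to $X_1$. From the fiber of $Y_1$ over $x_1$, we remove the closed subset where $g \circ \pi$ is undefined or has zero differential. In what remains of this fiber, the equation $g \circ \pi = c$ defines a smooth divisor through $t(x')$. Let $Y_1'$ be the dilatation of $Y_1$ along this divisor \cite[\S3.2]{BLR}; that is, we blow it up and remove the strict transform of the fiber. Then $Y_1'$ is smooth and quasi-projective over $X_1$, and $t$ lifts to a section $t'$ of $Y_1'$ with
\[ T_{t'} = \{ v \in T_t : d(g \circ \pi)(v) \text{ vanishes at } x' \}. \]
This subsheaf contains $\Ncal$ but not $T_t^{>0}$. Hence the kernel $\Ncal$ is unchanged, while $\deg(T_{t'}^{>0}) < \deg(T_t^{>0})$ by Lemma \ref{degree lemma}. Passing from $F$ to $F_1$ lowers $\td(s)$ by at most one, so the induction hypothesis over $F_1$ finishes the proof.
\end{proof}

\begin{defn}
A very free section $s$ is \emph{generic} if $\td(s) = \deg(T_s)$.
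\end{defn}

By Theorem \ref{jacobian} and Proposition \ref{td bound}, Lemma \ref{smooth diamonds} applies to every nonempty partially proper open subdiamond of $\Mcal_Y^\sm$ on which $\deg(T_s)$ is constant. In particular, the connected components of $\Mcal_Y^\sm$ are open, and generic sections are dense.

\begin{thm}\label{generic smoothness}
Let $Z \to Y$ be a morphism of quasi-projective $X$-schemes with $Y$ smooth. Let $\tilde{s} \in Z(X')$ lift a generic section $s$ of $Y$, and let $Y_1$ be a model of $K(\tilde{s})$ through which $\tilde{s}$ factors. Then $Y_1 \to Y$ is smooth along the section $s_{Y_1}$, and the kernel of $T_{Y_1} \to T_s$ is nonnegative.
\end{thm}

\begin{proof}
Let $\Ncal$ and $\mathcal{I}$ be the kernel and the image of $T_{Y_1} \to T_s$. The bundle $T_{Y_1}$ is positive by Theorem \ref{main}. Proposition \ref{td bound} and Lemma \ref{degree lemma} give
\[ \deg(T_s) = \td(s) \leq \deg(\mathcal{I}) + \deg(\Ncal/\Ncal^{>0}) \leq \deg(\mathcal{I}) \leq \deg(T_s). \]
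All inequalities are thus equalities. So $\mathcal{I} = T_s$, and all slopes of $\Ncal/\Ncal^{>0}$ are zero.
\end{proof}

Taking for $Z$ the Zariski closure of $s$, we see that a generic section of a connected $Y$ has Zariski dense image.

\begin{proof}[Proof of Theorem \ref{dimension}]
Let $s$ be a section in $\Mcal$, and let $Y$ be a model of $K(s)$ through which it factors. Then $Y$ maps birationally to the Zariski closure of $s$, and $t := s_Y$ is very free by Theorem \ref{main}. Proposition \ref{td bound} gives $\td(s) \leq \td(t) \leq \deg(T_t)$. Together with Proposition \ref{cd}, this proves
\[ \dim \Mcal \leq \dimtrg \Mcal \leq \sup \deg(T_t). \]

Conversely, take a pair $(Y, t)$ as in the statement and put $d := \deg(T_t)$. Let $Y^\circ \subset Y$ be a nonempty open subscheme on which $Y \to Z$ is an immersion. Consider the very free sections $t'$ of $Y$ which map into $\Mcal$, meet $Y^\circ$, and satisfy $\deg(T_{t'}) = d$. They form a partially proper open subdiamond $U \subset \Mcal_Y^\sm$. It contains the generic sections near $t$, so it is nonempty and has dimension $d$ by Lemma \ref{smooth diamonds}.

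Two sections in $U$ with the same image in $Z$ agree at the generic point of the curve, and hence are equal. So $|U| \to |\Mcal|$ is a continuous injection. It preserves strict chains of specializations, and we find $\dim \Mcal \geq d$.
\end{proof}

\begin{remark}
Let $\Vcal$ be a vector bundle on $Z$. The locus in $\Mcal_Z$ where $s^*\Vcal$ has a given HN polygon is isomorphic to a partially proper open subdiamond of the space of sections of a flag bundle of $\Vcal$, namely the locus where the graded pieces are semistable of the given slopes. Hence Theorem \ref{dimension} applies to it. The diamonds $\mathcal{S}\mathrm{urj}(\Ecal, \Fcal)_\Dcal$ of \cite{Hon1} arise by taking for $Z$ the scheme of surjections $\Ecal \to \Fcal$ and for $\Vcal$ the universal kernel.
\end{remark}

\subsection{Harder-Narasimhan filtrations}$ $

\begin{proof}[Proof of Theorem \ref{generic HN}]
By a \emph{chart} we mean a connected quasi-projective \'etale $Y$-scheme $Y'$, together with a filtration of $\Vcal|_{Y'}$ by subbundles. Consider the sections of $Y'$ over $\Mcal$ along which this filtration is the HN filtration. They form a partially proper open subdiamond, since semistability is an open condition. Its image $U(Y') \subset \Mcal$ is open by Corollary \ref{etale open} and is stable under specialization. The HN polygon is constant on the connected components of $U(Y')$.

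Let $\Mcal^\circ$ be the union of the sets $U(Y')$. Each $s \in Y(X')$ in $U(Y')$ lifts to $Y'$ over some extension of $F'$. The lift is defined over $F'$ itself, by Proposition \ref{rigidity} for the \'etale $X'$-scheme $Y' \times_Y X'$. So $\Mcal^\circ$ satisfies (ii).

We claim that $\Mcal^\circ$ contains every generic section $s$ in $\Mcal$. The HN filtration of $s^*\Vcal$ defines a lift $\tilde{s}$ of $s$ to a flag bundle $Z \to Y$. The bundle $\tilde{s}^*T_{Z/Y}$ is negative, being a successive extension of bundles $\mathcal{G}^\vee \otimes \mathcal{G}'$ where $\mathcal{G}$ and $\mathcal{G}'$ are graded pieces with $\mu(\mathcal{G}) > \mu(\mathcal{G}')$. Take $Y_1$ as in Theorem \ref{generic smoothness}. Since $Y_1 \to Z$ is generically an immersion, the nonnegative kernel of $T_{Y_1} \to T_s$ embeds into $\tilde{s}^*T_{Z/Y}$, and is therefore zero. Thus $Y_1 \to Y$ is \'etale along the section. Its \'etale locus, with the filtration pulled back from $Z$, is a chart which proves the claim.

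It follows that $\Mcal^\circ$ is dense. Put $d := \dim \Mcal$. The complement of $\Mcal^\circ$ is closed and generalizing, and all its points have transcendence degree less than $d$. By Proposition \ref{cd} it has dimension less than $d$, and by Lemma \ref{smooth diamonds} the diamond $\Mcal^\circ$ is connected. This proves (i), and allows us to use the same flag bundle $Z$ for all sections in $\Mcal^\circ$.

For (iii), let $Y'$ be a chart with $U(Y')$ nonempty, and let $Z(Y')$ be the closure of the image of $Y' \to Z$. It is integral and generically finite over $Y$, and contains the HN flags of all sections in $U(Y')$. A generic section in $U(Y')$ is Zariski dense in $Y$, so its lift is Zariski dense in $Y'$. Hence $Z(Y')$ is the Zariski closure of the HN flag of any such section. Therefore $Z(Y') = Z(Y'')$ whenever $U(Y')$ meets $U(Y'')$. As $\Mcal^\circ$ is connected, all the $Z(Y')$ coincide.
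\end{proof}

\subsection{Extensions and flag varieties}$ $

We use below that every nonempty open subdiamond of the space of sections of a vector bundle has an $F$-point (\cite[\S3.3]{BFH}; see also \cite[Proposition 3.1.2]{Hon1}).

\begin{proof}[Proof of Corollary \ref{extensions}]
Let $P$ be the polygon in the statement. For a closed pair $(\Dcal', \Fcal')$, the class $\xi$ maps to zero in $\mathrm{Ext}^1(\Fcal', \Dcal/\Dcal')$. Hence $\Ecal_\xi$ has a subbundle which is an extension of $\Fcal'$ by $\Dcal'$. This shows that $\HN(\Ecal_\xi) \geq P$ for all $\xi$.

Two sections of $\Ocal(k)$ without common zeros give an exact Koszul sequence
\[ 0 \longrightarrow \Ncal \longrightarrow \Wcal \longrightarrow \Tcal \longrightarrow 0 \]
with $\Wcal = \Ncal(k)^{\oplus 2}$ and $\Tcal = \Ncal(2k)$. We take $k$ so large that $\Wcal$ and $\Tcal$ are positive. Let $N$, $W$ and $Y$ be the total spaces of $\Ncal$, $\Wcal$ and $\Tcal$, regarded as group schemes over $X$. Then $W \to Y$ is an $N$-torsor, and $N$ acts on $\Dcal \oplus \Fcal$ by $n \cdot (d, f) = (d + nf, f)$. The associated vector bundle $\Vcal$ on $Y$ is equivariant for the translation action of $W$. For each $s \in H^0(X, \Tcal)$, the bundle $s^*\Vcal$ is one of the $\Ecal_\xi$.

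The diamond $\Mcal_Y = \Mcal_Y^\sm$ is the Banach-Colmez space of a positive bundle, and so is connected. Let $Z^\circ$ be the Zariski closure given by Theorem \ref{generic HN}(iii). Its construction is compatible with automorphisms of $(Y, \Vcal)$, so it is stable under translation by $H^0(X, \Wcal)$. This group is Zariski dense in the generic fiber $W_K$, since it is a $\Q_p$-vector space which spans $W_K$. Hence $Z^\circ_K$ is stable under $W_K$. As $W_K$ acts transitively on $Y_K$, all fibers of $Z^\circ_K \to Y_K$ are finite. The connected group $N_K$ preserves each fiber, and therefore fixes its points.

Now choose an $F$-point $s$ of $\Mcal^\circ$, and let $\Acal$ be a step in the HN filtration of $s^*\Vcal$. We have just seen that its generic fiber is stable under $N_K$. Hence $\Dcal' := \Acal \cap \Dcal$ and the saturation $\Fcal'$ of the image of $\Acal$ in $\Fcal$ form a closed pair. We have $\rk(\Acal) = \rk(\Dcal' \oplus \Fcal')$ and $\deg(\Acal) \leq \deg(\Dcal' \oplus \Fcal')$. Thus $\HN(s^*\Vcal) \leq P$.
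\end{proof}

For Corollary \ref{restriction}, we need to know that \'etale neighborhoods are Zariski open. The next lemma is an analogue of the theorem of Hironaka-Matsumura \cite{HM} on formal functions along subvarieties of projective space.

\begin{lemma}\label{G3}
Let $Y_0$ be a flag variety of a split reductive group $G$ over $\Q_p$, and let $s \in Y(X)$ be a very free section of $Y := Y_0 \times X$. If $s$ lifts to a connected quasi-projective \'etale $Y$-scheme $Y'$, then $Y' \to Y$ is an open immersion.
\end{lemma}

\begin{proof}
Call such a $Y'$, with its lift, a neighborhood of $s$. Let $\delta$ be its generic degree over $Y$, and let $\overline{Y}{}'$ be the normalization of $Y$ in its function field. By Zariski's main theorem, $Y'$ is open in $\overline{Y}{}'$. So it suffices to show that $\delta = 1$. We may assume that $n := \dim Y_0$ is positive.

We first bound $\delta$. Let $H$ be a very ample line bundle on $Y_0$, put $e := \deg(s^*H)$, and let $\lambda$ be the least slope of $T_s$. Let $\Rcal_m$ be the direct image on $X$ of the pullback of $H^m$ to $\overline{Y}{}'$. As a sheaf on $Y$, the structure sheaf of $\overline{Y}{}'$ is a quotient of a sum of copies of $H^{-c} \boxtimes \Ocal(-c)$ for some $c \geq 0$. By Serre vanishing, $\Rcal_m$ thus has slopes at least $-c$ for all large $m$.

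Filter $\Rcal_m$ by the order of vanishing along the lift of $s$. The $k$-th graded piece embeds into $\mathrm{Sym}^k(T_s^\vee) \otimes \Ocal(me)$, and the filtration ends at zero because $\overline{Y}{}'$ is integral. Since $\rk(\Rcal_m) \sim \delta (H^n) m^n/n!$, Lemma \ref{counting} gives
\[ \delta \cdot (H^n) \leq 2(2e/\lambda)^n. \]

We may therefore take $Y'$ with $\delta$ maximal. Two neighborhoods of maximal degree have isomorphic function fields over that of $Y$, since a component of their fiber product is again a neighborhood. Let $\Delta \subsetneq Y_K$ be the branch locus of $\overline{Y}{}'_K \to Y_K$. For $g \in G(\Q_p)$ close to $1$, the section $gs$ lifts to $Y'$ by Corollary \ref{etale open} and Proposition \ref{rigidity}. The composite of $Y' \to Y$ with $g^{-1}$ is then another neighborhood of $s$ of maximal degree, so $g^{-1}\Delta = \Delta$.

Such elements $g$ are Zariski dense in $G$, which acts transitively on $Y_0$. Hence $\Delta$ is empty. Now $\overline{Y}{}'_K$ is a connected finite \'etale cover of $Y_K$ with a $K$-point. Flag varieties are geometrically simply connected, so $\delta = 1$.
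\end{proof}

\begin{proof}[Proof of Corollary \ref{restriction}]
By Theorem \ref{generic HN}, it suffices to compute $\HN(s^*\Vcal)$ for a generic section $s$ of $Y := Y_0 \times X$. Let $\Acal \subset \Vcal$ be a subsheaf of rank $a$ on $Y_0$. As $s$ is Zariski dense, the map $\det \Acal \to \wedge^a \Vcal$ has nonzero pullback. So the saturation of the image of $s^*\Acal$ in $s^*\Vcal$ has rank $a$ and degree at least $\alpha(\det \Acal)$. This gives $\HN(s^*\Vcal) \geq \HN_\alpha(\Vcal)$.

For the converse, we enlarge $F$ so that $s$ is defined over it. By Theorem \ref{generic HN}(ii) and Lemma \ref{G3}, each step in the HN filtration of $s^*\Vcal$ extends to a subbundle on a Zariski open neighborhood of $s$. It then extends to a subsheaf $\Acal$ of $\Vcal$ on $Y$, say of rank $a$. Write $\det \Acal = \Lcal \boxtimes \Ocal(-e)$ with $\Lcal \in \Pic(Y_0)$. The nonzero map $\det \Acal \to \wedge^a \Vcal \boxtimes \Ocal$ forces $e \geq 0$. Thus we have
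\[ \deg(s^*\Acal) = \alpha(\Lcal) - e \leq \alpha(\det \Acal_K), \]
where $\Acal_K$ is the restriction of $\Acal$ to the generic fiber $Y_{0, K}$. HN filtrations commute with extensions of the ground field (see \cite[\S1.3 and \S1.6]{HL}). Hence the point $(a, \deg(s^*\Acal))$ lies on or below $\HN_\alpha(\Vcal)$, and the first statement follows.

Finally, a map $s$ of degree $e \geq 1$ to $\PP^n$ is very free, since $T_s$ is a quotient of $\Ocal(e)^{\oplus (n+1)}$. Such maps are given by the nowhere vanishing sections of $\Ocal(e)^{\oplus (n+1)}$. Those for which $\HN(s^*\Vcal) = \HN_\alpha(\Vcal)$ contain a nonempty open subdiamond, which has an $F$-point.
\end{proof}

\end{document}
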